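\documentclass[12pt,reqno]{amsart}

\usepackage{a4wide,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rado}{\mathfrak{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\begin{document}

\title{On Rado's theorem for most systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for all but a proportion $1/d$ of the partition regular systems of $k$ linear equations in $d$ variables (with $d$ large), and for all large $r$, every $r$-colouring of $\{1,\dots,N\}$ has a monochromatic solution as soon as $\log N\geq r^{1+O_k(\log d/d)}$. The exponent cannot be taken below $1$.
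\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Let $M$ be a $k\times d$ integer matrix with columns $a_1,\dots,a_d$. The Rado number $\Rado_M(r)$ is the least $N$ such that, however $[N]:=\{1,\dots,N\}$ is covered by $r$ colour classes, some class contains all the coordinates of a solution to $Mx=0$. When this is finite for every $r$ the matrix is called partition regular. Rado \cite[Satz IV]{Rad} determined these matrices. By his criterion a partition regular matrix has a non-empty set of columns summing to zero, and conversely it is enough to have such a set which also spans $\Q^k$.

Put $s:=a_1+\dots+a_d$. If $s=0$ then constant vectors are solutions and $\Rado_M(r)=1$. Otherwise
\begin{equation}\label{eqn.lower}
\Rado_M(r)\geq\exp(\Omega_M(r)),
\end{equation}
since for $\theta>1$ close enough to $1$ no interval $[\theta^j,\theta^{j+1})$ contains a solution (compare \cite[Theorem 5]{FK}). The question is how far this is from the truth.

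For $x+y=z$, Schur's original argument \cite{Sch} gives $\exp(r^{1+o(1)})$. For a general partition regular equation Cwalina and Schoen \cite{CS} obtained $\exp(r^{4+o(1)})$, and Sanders \cite{San26} recently improved this to $\exp(r^{2+o(1)})$. For general systems the bound is doubly exponential, $\exp(\exp(r^{O_M(1)}))$; this is also due to Sanders \cite{San20}, building on work of Chapman and Prendiville \cite{CP}.

Sanders traces his exponent $2$ to the use of Bourgain's Bohr set technique \cite{Bou}. The proof has $r^{1+o(1)}$ steps, and each of them dilates a Bohr set whose rank may be $r^{1+o(1)}$. We shall remove this dilation for most systems, and so come close to (\ref{eqn.lower}).

\begin{theorem}\label{thm.most}
Suppose that $k\in\N$, that $d$ is large in terms of $k$, and that $H$ is large in terms of $k$ and $d$. Then all but a proportion $1/d$ of the partition regular $k\times d$ matrices $M$ with entries in $\{-H,\dots,H\}$ have
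\begin{equation*}
\exp(\Omega_M(r))\leq \Rado_M(r)\leq \exp\big(r^{1+O_k(\log d/d)}\big)
\end{equation*}
for all $r$ sufficiently large in terms of $M$.
\end{theorem}

This is new already for $k=1$. Exponent $1$ is known for those equations which can be deduced from Ramsey's theorem for graphs; see \cite{Kos} and \cite[\S1.2]{San26}, and \cite{MMPZ,HLPP} for finer results on Schur-like equations. The coefficients of such an equation satisfy at least two independent relations with coefficients in $\{-1,0,1\}$, coming from the vertices of the graph. These equations therefore make up a vanishing proportion of those in Theorem \ref{thm.most}. As far as we know, no exponent below $2$ was available for a typical equation.

The outer iteration in our proof is the usual one, which increases the largest density of a translate of some colour class. It goes back to Shkredov \cite[Theorem 24]{Shk} and Chapman and Prendiville \cite{CP}. We run it with Gaussian measures on lattices in place of Bohr sets, and at each step we narrow the Gaussian in only a few directions. This is made possible by a theorem about solving linear equations in subsets of Gaussian space, with bounds independent of the dimension, which we prove in \S\ref{sec.toy}. In \S\ref{sec.proof} we transfer it to the integers. The appendices contain the more standard tools.

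\subsection{Which systems are covered?} Theorem \ref{thm.most} comes from an explicit criterion. It asks that a zero-sum set of columns should not depend too heavily on a few of its members, either over the reals or modulo primes.

\begin{theorem}\label{thm.main}
Suppose that $\delta>0$ is sufficiently small in terms of $k$, and that $I\subset[d]$ has $\sum_{i\in I}a_i=0$. Write $Z:=\{\sum_{i\in I}t_ia_i: t_i\in[-1,1]\}$, and suppose that
\begin{enumerate}
\item $a_i\in\delta Z$ for all $i\in I$, and $s\in\delta^{1/2}Z$;
\item there are six disjoint subsets of $I$, each of size at most $k+1$, such that the columns in each generate $\Z^k$.
\end{enumerate}
Then $\Rado_M(r)\leq\exp(r^{1+O_k(\delta)})$ for all $r$ sufficiently large in terms of $M$ and $\delta$.
\end{theorem}

For one equation $Z=[-W,W]$, where $W=\sum_{i\in I}|a_i|$. The hypotheses are then met if $\max_{i\in I}|a_i|\leq\delta W$, $|s|\leq\delta^{1/2}W$, and $I$ contains six disjoint coprime pairs of coefficients. For example, if $p_1,\dots,p_n$ are distinct primes in $[P,2P]$ and $|b|\leq P\sqrt n$, then
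\begin{equation*}
p_1(x_1-y_1)+\dots+p_n(x_n-y_n)=bz
\end{equation*}
has Rado number at most $\exp(r^{1+O(1/n)})$ for $n$ and $r$ large.

The method has two limitations. It does not give exponent exactly $1$ for any fixed system. It also needs many variables, so it says nothing about short equations such as $ax-ay=bz$.

\section{The toy}\label{sec.toy}

Subspaces never need dilating, so a finite field model would hide the difficulty we are concerned with. Our toy is instead Gaussian space, which keeps the geometry of a Bohr set and forgets its arithmetic. Throughout the paper $r$ is large, and
\begin{equation*}
L:=\log r\quad\text{and}\quad \rho:=r^{-3k-22}.
\end{equation*}

We write $\gamma$ for the standard Gaussian measure on whichever finite-dimensional Euclidean space is in play, $\phi$ for its density, and $P_V$ for orthogonal projection onto $V$. For a Borel function $f:E\to[0,1]$ and a subspace $V\leq E$ put
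\begin{equation*}
\E f:=\int f\dd\gamma\quad\text{and}\quad \E(f|V)(y):=\int_{V^\perp}f(y+x)\dd\gamma(x)\text{ for }y\in V.
\end{equation*}
Let $\mu_f$ be the probability measure proportional to $f\dd\gamma$. We call $f$ \emph{$(q,\kappa)$-flat} if $\E(f|V)\leq(1+\kappa)\E f$ everywhere, for every $V$ of dimension at most $q$.

We use two classical inequalities. The first is Gaussian concentration \cite{Mau}:
\begin{equation}\label{eqn.conc}
\gamma(K)\cdot\gamma\{x:\dist(x,K)>u\}\leq e^{-u^2/4}\text{ for all Borel $K$ and }u\geq0.
\end{equation}
The second is Talagrand's transport inequality \cite{Tal}: if a probability measure $\nu$ has density at most $K$ with respect to $\gamma$, then some map pushing $\gamma$ forward to $\nu$ has mean square displacement at most $2\log K$. The triangular map in Talagrand's proof depends measurably on any parameters.

Fix an inner product on $\R^k$, and norm $\R^k\otimes E=E^k$ by the induced inner product, so that $|a\otimes x|=|a||x|$. For $b\in\R^k$ and $e\in\R^k\otimes E$ the contraction $\langle b,e\rangle\in E$ has norm at most $|b||e|$. Given non-zero vectors $(a_i)_{i\in J}$ in $\R^k$, define
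\begin{equation*}
w(J):=\sum_{i\in J}|a_i|\quad\text{and}\quad T_J(\theta):=\sum_{i\in J}\frac{\langle a_i,\theta\rangle}{|a_i|}a_i.
\end{equation*}
The operator $T_J$ has trace $w(J)$, and we write $\tau(J)$ for its least eigenvalue. A \emph{Gaussian solution} for $J$ is a family of standard Gaussians $(G_i)_{i\in J}$ in $E$ with $\sum_{i}a_i\otimes G_i=0$. By Lemma \ref{lem.coupling} there is one whenever $|a_i|\leq\tau(J)/10$ for all $i\in J$.

\begin{theorem}\label{thm.toy}
There is $K=O_k(1)$ such that the following holds when $\delta$ is small in terms of $k$, and $r$ is large in terms of $k$, $\delta$ and $|J|$. Suppose that
\begin{equation}\label{eqn.weights}
|a_i|\leq k\delta\text{ for all }i\in J,\qquad w(J)\leq k^2,\qquad \tau(J)\geq 1/(2k^2).
\end{equation}
For each $i\in J$ let $F_i\subset E$ be closed, and let $f_i:E\to[0,1]$ be an $(r^{K\delta},L^{-1/2})$-flat function which vanishes off $F_i$ and has $\E f_i\geq r^{-2}$. Then there are $x_i\in F_i$ with $|\sum_{i\in J}a_i\otimes x_i|\leq\rho/r$.
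\end{theorem}

Couplings of Gaussians are also used to study sums of large subsets of Gaussian space in the work of Song \cite{Son} and Hua, Song and Tudose \cite{HST} on Talagrand's convexity problem. Our sets are small, and we proceed differently. We transport a Gaussian solution into the sets $F_i$, which creates an error. Each half of the variables then absorbs the error made by the other half, of which it is independent. The absorption is done by the next lemma: outside a few directions, a typical point of $F$ can be moved by a prescribed vector and returned to $F$ with a much smaller correction.

\begin{lemma}\label{lem.absorb}
Suppose that $F\subset E$ is closed, and $f:E\to[0,1]$ is $(1,1)$-flat, vanishes off $F$, and has $\alpha:=\E f\geq r^{-2}$. Suppose also that $U\leq E$, $\sigma\in(0,1/2]$ and $R>0$. Then there is $U'\leq U$ with
\begin{equation*}
\dim U/U'\leq q:=(R/\sigma)^2\exp(4R^2+\sqrt L)L^2
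\end{equation*}
such that every $z\in U'$ with $|z|\leq R$ has
\begin{equation*}
\mu_f\big\{x:\dist\big(x+z,F\cap(x+U)\big)>5\sigma\sqrt L\big\}=O(L^{-1/2}).
\end{equation*}
\end{lemma}
\begin{proof}
Put $\kappa:=\sqrt{1-\sigma^2}$. For $t\in E$ and $g\in U$ let
\begin{equation*}
x(t,g):=P_{U^\perp}t+\kappa P_Ut+\sigma g\quad\text{and}\quad h(t):=\int_Uf(x(t,g))\dd\gamma(g).
\end{equation*}
If $t$ and $g$ are independent standard Gaussians then $x(t,g)$ is a standard Gaussian, so $\E h=\alpha$. Let $\nu$ be the probability measure $\alpha^{-1}f(x(t,g))\dd\gamma(t)\dd\gamma(g)$. Under $\nu$, the law of $x(t,g)$ is $\mu_f$ and the law of $t$ is $\mu_h$.

On each translate of $U$ the function $h$ is either identically zero, or positive and smooth. In the second case, a unit vector $u\in U$ has $\partial_uh(t)=\kappa\sigma^{-1}h(t)\beta$, where $\beta$ is the mean of $\langle g,u\rangle$ under the probability measure $h(t)^{-1}f(x(t,g))\dd\gamma(g)$. Jensen's inequality gives $e^{\beta^2}\leq e^{\beta^2/2}/h(t)$, that is $\beta^2\leq2\log(1/h(t))$. Hence the gradient of $\sqrt h$ along $U$ has squared length at most $h\log(1/h)/(2\sigma^2)$.

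By concavity, the quadratic form $Q(u):=\E(\partial_u\sqrt h)^2$ on $U$ therefore has trace at most $\alpha\log(1/\alpha)/(2\sigma^2)\leq\alpha L/\sigma^2$. Discarding at most $q$ of its eigenvectors leaves a subspace $U'$ on which $Q(u)\leq\alpha L|u|^2/(\sigma^2q)$.

Let $z\in U'$ have $0<|z|\leq R$ (the case $z=0$ is trivial). Put $z':=z/\kappa$, so that $|z'|\leq2R$ and $x(t+z',g)=x(t,g)+z$. Let
\begin{equation*}
\Omega:=\{t:|\langle t,z'\rangle|\leq|z'|L^{1/4}\}.
\end{equation*}
We have $P_Ut=\kappa P_Ux(t,g)+\sigma g'$, where $g':=\sigma P_Ut-\kappa g$ is a standard Gaussian independent of $x(t,g)$, under $\nu$ as well as under $\gamma\times\gamma$. By flatness $\int\langle t,z'\rangle^2\dd\nu\leq2|z'|^2$, and so $\nu(t\notin\Omega)\leq2L^{-1/2}$.

For $t\in\Omega$ and $0\leq\xi\leq1$ we have $\phi(t)\leq\exp(4R^2+\sqrt L)\phi(t+\xi z')$. Integrating along the segment from $t$ to $t+z'$ and using the Cauchy--Schwarz inequality,
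\begin{equation*}
\int_\Omega\big(\sqrt{h(t+z')}-\sqrt{h(t)}\big)^2\dd\gamma(t)\leq\exp(4R^2+\sqrt L)Q(z')\leq4\alpha/L.
\end{equation*}
The integrand is at least $h(t)/4$ wherever $h(t+z')<h(t)/4$. Also $\nu(h(t)<r^{-3})\leq1/r$. It follows that $h(t+z')\geq r^{-3}/4$ outside a set of $\nu$-measure $O(L^{-1/2})$.

For such $t$, the closed set $K_t:=\{g\in U:x(t+z',g)\in F\}$ has $\gamma(K_t)\geq r^{-3}/4$. By (\ref{eqn.conc}), the set of $g$ at distance more than $5\sqrt L$ from $K_t$ has Gaussian measure at most $4r^{-13/4}$. Since $\nu\leq r^2\,\gamma\times\gamma$, these pairs $(t,g)$ have $\nu$-measure $O(1/r)$. For any remaining pair there is $g^*\in K_t$ with $|g^*-g|\leq5\sqrt L$, and then $x(t,g)+z+\sigma(g^*-g)\in F$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.toy}]
Let $\ell:=\lfloor c/\delta\rfloor$, where $c>0$ is small in terms of $k$. By Lemma \ref{lem.split} we can partition $J$ into $4\ell$ \emph{blocks}, each with
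\begin{equation*}
\tau\geq 1/(16k^2\ell)\geq10k\delta\quad\text{and}\quad w=O_k(\delta).
\end{equation*}
Divide the blocks into two halves $J^+$ and $J^-$. Divide each half into $\ell$ \emph{layers}, the first consisting of $\ell+1$ blocks and the others of one block each. The first layers have $\tau\geq1/(16k^2)$.

With $C=O_k(1)$ to be chosen, put
\begin{equation*}
\sigma_j:=(\rho r^{-2})^{j/\ell},\qquad R_1:=C\sqrt{\delta L},\qquad R_j:=\sigma_{j-1}L\text{ for }j\geq2.
\end{equation*}
We define subspaces $E=U_\ell\geq U_{\ell-1}\geq\dots\geq U_0$ in turn. Given $U_j$, apply Lemma \ref{lem.absorb} with $U_j$, $\sigma_j$ and $R_j$ to every $f_i$ with $i$ in the $j$th layer of either half, and let $U_{j-1}$ be the intersection of the resulting subspaces. We have $R_j/\sigma_j\leq r^{(3k+24)/\ell}L$ and $\exp(4R_j^2)\leq r^{4C^2\delta}$. Consequently $V:=U_0^\perp$ has dimension at most $r^{K\delta}-1$ for a suitable $K=O_k(1)$.

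\smallskip
\emph{Making the error.} Take a Gaussian solution for each block, independently, to get $(G_i)_{i\in J}$. Write $\alpha_i:=\E f_i$, and call $i$ \emph{good} if $y:=P_VG_i$ has $\E(f_i|V)(y)\geq\alpha_i/2$. By flatness and Markov's inequality, $i$ is good with probability at least $1-2L^{-1/2}$.

If $i$ is good, let $X_i$ be the image of $G_i$ under Talagrand's map from the Gaussian measure on $y+U_0$ to the probability measure obtained by weighting it by $f_i$. Otherwise let $X_i:=G_i$. Then
\begin{equation*}
X_i-G_i\in U_0\quad\text{and}\quad\E|X_i-G_i|^2\leq2\log(2/\alpha_i)\leq5L,
\end{equation*}
and the law of $X_i$, restricted to the event that $i$ is good, is at most $2\mu_{f_i}$. For a unit vector $u\in U_0$, flatness on $V+\R u$ shows that the law of $\langle X_i,u\rangle$ has density at most $4$ with respect to $\gamma$. Hence $|\E(X_i-G_i)|\leq4$.

Now consider
\begin{equation*}
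e_0^\pm:=\sum_{i\in J^\pm}a_i\otimes X_i=\sum_{i\in J^\pm}a_i\otimes(X_i-G_i)\in\R^k\otimes U_0.
\end{equation*}
The blocks are independent, so their variances add, and
\begin{equation*}
\E|e_0^\pm|^2\leq(4k^2)^2+2\ell\cdot O_k(\delta^2)\cdot5L=O_k(\delta L).
\end{equation*}
The implied constant does not depend on $C$. We choose $C$ so that each of the two inequalities $|e_0^\pm|\leq R_1/(16k^2)$ holds with probability at least $9/10$.

\smallskip
\emph{Absorbing the error.} Let $H_1,\dots,H_\ell$ be the layers of $J^-$. We use them in order to reduce $e_0^+$. Suppose that $e_{j-1}^+\in\R^k\otimes U_{j-1}$ has been determined from the variables indexed by $J^+\cup H_1\cup\dots\cup H_{j-1}$. Suppose also that its norm is at most $R_1/(16k^2)$ if $j=1$, and at most $5k^2\sigma_{j-1}\sqrt L$ if $j\geq2$.

Let $(b_i)_{i\in H_j}$ be the vectors from Lemma \ref{lem.coupling}, and put $z_i:=-\langle b_i,e_{j-1}^+\rangle$. Then $z_i\in U_{j-1}$, $|z_i|\leq R_j$, and $\sum_{i\in H_j}a_i\otimes z_i=-e_{j-1}^+$. The vector $z_i$ is independent of $G_i$. So, by the choice of $U_{j-1}$, with probability $1-o(1)$ there is for every $i\in H_j$ a point
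\begin{equation*}
x_i\in F_i\cap(X_i+U_j)\quad\text{with}\quad|x_i-X_i-z_i|\leq5\sigma_j\sqrt L.
\end{equation*}
To make the choice measurable, take the lexicographically first of the nearest points. Then
\begin{equation*}
e_j^+:=e_{j-1}^++\sum_{i\in H_j}a_i\otimes(x_i-X_i)=\sum_{i\in H_j}a_i\otimes(x_i-X_i-z_i)
\end{equation*}
lies in $\R^k\otimes U_j$ and has norm at most $5k^2\sigma_j\sqrt L$, so the process can continue.

Separately, and starting from the same points $X_i$, use the layers of $J^+$ to reduce $e_0^-$. Both processes run to completion with probability at least $4/5-o(1)$. When they do, we have a point $x_i\in F_i$ for every $i\in J$, and
\begin{equation*}
\Big|\sum_{i\in J}a_i\otimes x_i\Big|=|e_\ell^++e_\ell^-|\leq10k^2\rho r^{-2}\sqrt L\leq\rho/r.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorems \ref{thm.most} and \ref{thm.main}}\label{sec.proof}

We begin by checking that the criterion is usually satisfied.

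\begin{proof}[Proof of Theorem \ref{thm.most} assuming Theorem \ref{thm.main}]
In this proof norms are the standard ones, and $o(1)$ refers to $H\to\infty$. Put $X:=(2H+1)^{k(d-1)}$. For non-empty $I\subset[d]$, let $\mathcal M_I$ be the set of matrices with entries in $\{-H,\dots,H\}$ and $\sum_{i\in I}a_i=0$.

A sum of at most $d$ independent uniform elements of $\{-H,\dots,H\}$ is symmetric and unimodal with variance $O(dH^2)$, so it lies in $[-H,H]$ with probability $\Omega(d^{-1/2})$. Hence $|\mathcal M_I|=\Omega_k(d^{-k/2}X)$. Two different sets $\mathcal M_I$ meet in $o(X)$ matrices. If $|I|>k$, then the columns in $I$ span $\Q^k$ for all but $o(X)$ members of $\mathcal M_I$. The number of partition regular matrices is therefore $\Omega_k(2^dd^{-k/2}X)$.

Every partition regular matrix lies in some $\mathcal M_I$, and $|\mathcal M_I|\leq X$. The sets $I$ with $|I|<d/4$ or $I=[d]$ contribute at most $2^de^{-\Omega(d)}X$ matrices. For any other $I$, fix $j\in I$. A member of $\mathcal M_I$ is determined by its columns other than $a_j$. If these are chosen independently and uniformly, then the following all hold except with probability $d^{-k-2}+e^{-\Omega_k(d)}+o(1)$.
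\begin{itemize}
\item The vector $s=\sum_{i\notin I}a_i$ is non-zero and has $|s|=O_k(H\sqrt{d\log d})$. This is Hoeffding's inequality.
\item Every unit vector $\theta$ has $\sum_{i\in I\setminus\{j\}}|\langle a_i,\theta\rangle|=\Omega_k(dH)$, so that $Z$ contains a centred ball of radius $\Omega_k(dH)$. This follows from Hoeffding's inequality applied to the points of a net of size $O_k(1)$.
\item Among $\Omega_k(d)$ fixed disjoint subsets of $I\setminus\{j\}$ of size $k+1$, at least six generate $\Z^k$. Indeed, each does so independently with probability $\prod_{n=2}^{k+1}\zeta(n)^{-1}+o(1)$, by a result of Maze, Rosenthal and Wagner \cite{MRW}.
\end{itemize}
When they hold, (\ref{eqn.lower}) applies, and so does Theorem \ref{thm.main} with $\delta=O_k(\log d/d)$. Summing over $I$, the exceptional proportion is $O_k(d^{-2})$, which is at most $1/d$.
\end{proof}

\subsection{Notation} From now on $M$, $I$ and $\delta$ are as in Theorem \ref{thm.main}, and $o(1)$ refers to $r\to\infty$. We may assume that $s\neq0$ and that no column in $I$ is zero. Write $a_0:=s$. The variables outside $I$ will all take the same value, so it is enough to solve $\sum_{i\in I\cup\{0\}}a_ix_i=0$.

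By John's theorem we may choose the inner product on $\R^k$ so that $Z$ lies between the centred balls of radii $1$ and $k$. Then $1\leq\sum_{i\in I}|\langle a_i,\theta\rangle|\leq k$ for every unit vector $\theta$. Summing over an orthonormal basis gives $w(I)\leq k^2$, and the Cauchy--Schwarz inequality then gives $\tau(I)\geq k^{-2}$. Moreover $|a_i|\leq k\delta$ for $i\in I$, and $|a_0|\leq k\sqrt\delta$.

Set aside the six generating sets, and split the rest of $I$ by Lemma \ref{lem.split} in the proportions $20k^3\sqrt\delta$ and $1-20k^3\sqrt\delta$. Add four of the generating sets and the index $0$ to the first part to form $J_0$. Add the other two generating sets to the second part to form $J_1$. For small $\delta$ we then have
\begin{equation}\label{eqn.parts}
\tau(J_0)\geq10k\sqrt\delta,\qquad w(J_0)=O_k(\sqrt\delta),\qquad J_1\text{ satisfies (\ref{eqn.weights})}.
\end{equation}
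In particular both $J_0$ and $J_1$ have Gaussian solutions. Put
\begin{equation*}
\eta:=\rho r^{-6}\quad\text{and}\quad\epsilon:=K'\delta,
\end{equation*}
where $K'=O_k(1)$ is at least the constant $K$ of Theorem \ref{thm.toy} and will be fixed in the proof of Lemma \ref{lem.iteration}. We may assume that $\epsilon\leq1/4$.

A \emph{frame} $\cF=(E,\Lambda,\pi)$ consists of a Euclidean space $E$, a lattice $\Lambda$ spanning $E$, and a homomorphism $\pi:\Lambda\to\Z$. It is \emph{fine} if $\Lambda$ has covering radius at most $\eta$. The zero lattice counts as fine and has determinant $1$. For $v\in E$, let $\gamma_{\Lambda,v}$ be the probability measure on $\Lambda$ proportional to $\phi(\lambda-v)$. For $A\subset\Z$ put
\begin{equation*}
S(A;\cF):=\sup_{n\in\Z,\,v\in E}\gamma_{\Lambda,v}\{\lambda:n+\pi(\lambda)\in A\}.
\end{equation*}

We shall modify frames in three ways, with $\pi$ carried along in the obvious manner.
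\begin{itemize}
\item To \emph{extend} by a homomorphism $\theta:\Lambda\to(\R/\Z)^m$, pass to the lattice of $(\lambda,u)\in\Lambda\times\R^m$ with $u+\Z^m=\theta(\lambda)$. The dimension increases by $m$ and the determinant is unchanged.
\item To \emph{stretch} by $Q\geq1$ along $V\leq E$, apply the linear map which multiplies $V$ by $Q$ and fixes $V^\perp$. The determinant is multiplied by $Q^{\dim V}$.
\item To \emph{cut} along a primitive vector $\xi$ of the dual lattice, pass to $\Lambda\cap\xi^\perp$. The dimension drops by one and the determinant is multiplied by $|\xi|$.
\end{itemize}

None of these decreases $S(A;\cF)$. For a stretch, this is because $\phi$ is an average of translates of the Gaussian density $\phi_{V,\sigma}$ which has variance $\sigma^2=Q^{-2}$ on $V$ and $1$ on $V^\perp$. For an extension or a cut, the new lattice $\Lambda'$ is a subgroup of $\Lambda\times\R^m$ (with $m=0$ for a cut), spanning some space $E'$. If $p$ has law $\gamma_{\Lambda,v}\times\gamma$, then
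\begin{equation}\label{eqn.coset}
\text{given }p\in p_0+\Lambda',\text{ the law of }p-p_0\text{ is }\gamma_{\Lambda',c},\text{ where }c=P_{E'}((v,0)-p_0),
\end{equation}
and we average over cosets.

Banaszczyk's transference theorem \cite{Ban} says that the covering radius of $\Lambda$, multiplied by the length of the shortest non-zero dual vector, is at most $(\dim E)/2$. So a frame which is not fine can be cut along some $\xi$ with $|\xi|\leq(\dim E)/\eta$. To \emph{prune} a frame is to do this until it is fine. A similar descent for Gaussian sums over lattices is used by Green and Tao \cite[Appendix A]{GT}.

A \emph{refinement} of a fine frame is any frame obtained by extending with $m\leq L^8$, pruning, stretching by at most $1/\eta$ along a subspace of dimension at most $r^\epsilon$, and pruning again. Refinements are fine.

\subsection{The main iteration lemma} The next lemma is where we save on the usual argument: the increment is obtained without narrowing the Gaussian in most directions.

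\begin{lemma}[Iteration lemma]\label{lem.iteration}
Suppose that $\cF=(E,\Lambda,\pi)$ is fine with $\dim E\leq r^2/2$, and that $A\subset\Z$ has $\gamma_{\Lambda,0}(\pi^{-1}(A))\geq1/(2r)$. Then either there is $x\in A^d$ with $Mx=0$, or some refinement $\cF'$ of $\cF$ has $S(A;\cF')>(1+r^{-\epsilon})S(A;\cF)$.
\end{lemma}

The variables in $J_0$ will supply a translate of a very narrow Bohr set, and Theorem \ref{thm.toy} will show that the variables in $J_1$ can hit it.

\begin{proof}
Suppose that there is no such refinement, and put $S^*:=(1+2r^{-\epsilon})S(A;\cF)$. Let $(E',\Lambda',\pi')$ be either $\cF$ or a frame obtained from it by extending (with $m\leq L^8$) and pruning. Stretching this frame by $1/\sigma$ along $V$ gives covering radius at most $\eta/\sigma$, and pruning afterwards does not decrease $S$. By Lemma \ref{lem.mass} it follows that
\begin{equation}\label{eqn.ceiling}
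\det\Lambda'\sum_{\lambda\in\Lambda':\,n'+\pi'(\lambda)\in A}\phi_{V,\sigma}(\lambda-c)\leq S^*
\end{equation}
whenever $n'\in\Z$, $c\in E'$, $\dim V\leq r^\epsilon$ and $\rho r^{-3}\leq\sigma\leq1$.

Choose $n\in\Z$ and $v\in E$ such that $A':=\{\lambda\in\Lambda:n+\pi(\lambda)\in A\}$ has
\begin{equation*}
\gamma_{\Lambda,v}(A')\geq(1-r^{-\epsilon})S(A;\cF)\geq1/(4r).
\end{equation*}
Translating by a lattice vector, we may assume that $|v|\leq\eta$. Put $A_0:=\pi^{-1}(A)$, and $A_i:=A'$ for $i\in I$. It suffices to find $\lambda_i\in A_i$ with
\begin{equation}\label{eqn.goal}
\sum_{i\in J_0\cup J_1}a_i\otimes\lambda_i=0.
\end{equation}
Indeed, since $\sum_{i\in I}a_i=0$, we can then take $x_i:=n+\pi(\lambda_i)$ for $i\in I$ and $x_i:=\pi(\lambda_0)$ for $i\notin I$.

\smallskip
\emph{Step 1: the target.} Let $\cB:=\{\lambda\in\Lambda:|\lambda|\leq r^{-2}\}$, and let $A''$ be the set of $t\in\Lambda$ with $|A'\cap(t+\cB)|\geq|\cB|/(16r)$. By Lemma \ref{lem.mass}, translation by an element of $\cB$ moves $\gamma_{\Lambda,v}$ by at most $2\eta+r^{-2}$ in total variation. Averaging gives $\gamma_{\Lambda,v}(A'')\geq1/(16r)$.

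By Lemma \ref{lem.mass} again, the $\eta$-neighbourhoods of $A_0$, $A'$ and $A''$ each have Gaussian measure at least $r^{-2}$. By (\ref{eqn.conc}), a standard Gaussian is therefore within $5\sqrt L$ of any given one of these sets with probability $1-o(1)$. Applying this to a Gaussian solution for $J_0$, we find points $(t_i)_{i\in J_0}$ with
\begin{equation*}
\Big|\sum_{i\in J_0}a_i\otimes t_i\Big|\leq5\sqrt L\,w(J_0),
\end{equation*}
where $t_i\in A''$ if $i$ is in one of the four generating sets, and $t_i\in A_i$ otherwise.

Apply Proposition \ref{prop.bog} to the sets $(A'-t_i)\cap\cB$ for $i$ in the four generating sets. In view of (\ref{eqn.parts}), we obtain $e\in\Lambda^k$ with $|e|=O_k(\sqrt{\delta L})$, and $\theta:\Lambda\to(\R/\Z)^m$ with $m\leq L^8$, such that
\begin{equation}\label{eqn.target}
e+y\in\sum_{i\in J_0}a_i\otimes A_i\quad\text{whenever }y\in\Lambda^k\text{ has }|y_j|,\|\theta(y_j)\|_\infty\leq\rho\text{ for all }j\in[k].
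\end{equation}

\smallskip
\emph{Step 2: moving the centres.} Let $(b_i)_{i\in J_1}$ be the vectors from Lemma \ref{lem.coupling}, and put $v_i:=v-\langle b_i,e+\sum_{j\in J_1}a_j\otimes v\rangle$. Then
\begin{equation*}
\sum_{i\in J_1}a_i\otimes v_i=-e\quad\text{and}\quad|v_i-v|=O_k(\sqrt{\delta L}).
\end{equation*}
The implied constant does not depend on $K'$. We now fix $K'$ so large that $\exp(|v_i-v|^2)\leq r^{\epsilon/4}$. We claim that
\begin{equation}\label{eqn.moved}
\gamma_{\Lambda,v_i}(A')\geq(1-L^{-2})S^*\text{ for all }i\in J_1.
\end{equation}
Write $v_i=v+hu$ with $|u|=1$, and for $y\in\R$ let
\begin{equation*}
\psi(y):=\det\Lambda\sum_{\lambda\in A'}\phi_{\R u,1/\sqrt2}(\lambda-v-yu).
\end{equation*}
By (\ref{eqn.ceiling}), $0\leq\psi\leq S^*$. Let $\omega_h$ be the normal density on $\R$ with mean $h$ and variance $1/2$. By Lemma \ref{lem.mass}, $\int\psi\omega_h$ is within a factor $e^{\eta^2/2}$ of $\gamma_{\Lambda,v+hu}(A')$, and similarly with $0$ in place of $h$. In particular $\int(S^*-\psi)\omega_0\leq4r^{-\epsilon}S^*$. Since $\int\omega_h^2/\omega_0=e^{2h^2}$, the Cauchy--Schwarz inequality gives
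\begin{equation*}
\int(S^*-\psi)\omega_h\leq2r^{-\epsilon/2}e^{h^2}S^*\leq2r^{-\epsilon/4}S^*,
\end{equation*}
and (\ref{eqn.moved}) follows.

\smallskip
\emph{Step 3: choosing cosets.} Extend $\cF$ by $\theta$ and prune, to get a fine frame $(E_1,\Lambda_1,\pi_1)$ with $\dim E_1\leq r^2$. For $i\in J_1$ and $p=(g,u)\in\Lambda\times\R^m$ put
\begin{equation*}
c_i(p):=P_{E_1}((v_i,0)-p)\quad\text{and}\quad D(p):=\{\lambda\in\Lambda_1:n+\pi(g)+\pi_1(\lambda)\in A\}.
\end{equation*}
The quantity $\gamma_{\Lambda_1,c_i(p)}(D(p))$ never exceeds $S^*$. By (\ref{eqn.coset}), its mean when $p$ has law $\gamma_{\Lambda,v_i}\times\gamma$ is $\gamma_{\Lambda,v_i}(A')$. By (\ref{eqn.moved}) and Markov's inequality, it is at least $(1-1/L)S^*$ with probability at least $1-1/L$.

As $J_1$ contains two disjoint generating sets, Lemma \ref{lem.discrete} provides random $(g_i)_{i\in J_1}$ in $\Lambda$ with $\sum_ia_i\otimes g_i=-e$, where the law of $g_i$ is at most $2\gamma_{\Lambda,v_i}$. Let $(u_i)_{i\in J_1}$ be an independent Gaussian solution in $\R^m$. By the union bound we may fix values $p_i=(g_i,u_i)$ such that $c_i:=c_i(p_i)$ and $D_i:=D(p_i)$ satisfy
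\begin{equation}\label{eqn.dense}
\gamma_{\Lambda_1,c_i}(D_i)\geq(1-1/L)S^*\text{ for all }i\in J_1.
\end{equation}
By construction we also have $\sum_{i\in J_1}a_i\otimes c_i=0$.

\smallskip
\emph{Step 4: applying the toy.} Put $\sigma:=\rho r^{-3}$ and $\kappa:=\sqrt{1-\sigma^2}$. For $x\in E_1$ define
\begin{equation*}
\tilde f_i(x):=\frac12\det\Lambda_1\sum_{\lambda\in D_i}\phi_{E_1,\sigma}(\lambda-c_i-\kappa x).
\end{equation*}
This is at most $1$ by Lemma \ref{lem.mass}. For $V\leq E_1$, integrating over $V^\perp$ gives
\begin{equation*}
\E(\tilde f_i|V)(y)=\frac12\det\Lambda_1\sum_{\lambda\in D_i}\phi_{V,\sigma}(\lambda-c_i-\kappa y).
\end{equation*}
By (\ref{eqn.ceiling}) this is at most $S^*/2$ whenever $\dim V\leq r^\epsilon$. Taking $V=\{0\}$ and using (\ref{eqn.dense}) shows that $\E\tilde f_i\geq e^{-\eta^2/2}(1-1/L)S^*/2$.

Let $F_i$ be the closed set of $x$ such that $|\lambda-c_i-\kappa x|\leq\sigma r^2$ for some $\lambda\in D_i$. If $|u|>\sigma r^2$ then $\phi_{E_1,\sigma}(u)\leq2^{r^2/2}e^{-r^4/4}\phi_{E_1,\sqrt2\sigma}(u)$, so by Lemma \ref{lem.mass} we have $\tilde f_i\leq e^{-r}$ off $F_i$. Hence $f_i:=\tilde f_i1_{F_i}$ has $\E f_i\geq(1-2/L)S^*/2\geq r^{-2}$, and is $(r^\epsilon,L^{-1/2})$-flat.

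Theorem \ref{thm.toy} now gives $x_i\in F_i$ with $|\sum_{i\in J_1}a_i\otimes x_i|\leq\rho/r$. Let $\lambda_i'\in D_i$ be the corresponding lattice points. Since $\sum_ia_i\otimes c_i=0$,
\begin{equation*}
\Big|\sum_{i\in J_1}a_i\otimes\lambda_i'\Big|\leq\rho/r+k^2\sigma r^2=O_k(\rho/r).
\end{equation*}
Each of the $k$ coordinates of this sum is therefore an element $(y_j,u_j')$ of $\Lambda_1$ of norm at most $\rho$. As $u_j'+\Z^m=\theta(y_j)$, we have $|y_j|,\|\theta(y_j)\|_\infty\leq\rho$.

For $i\in J_1$, let $\lambda_i$ be the $\Lambda$-component of $p_i+\lambda_i'$. Then $\lambda_i\in A'$ and $\sum_{i\in J_1}a_i\otimes\lambda_i=-e+y$. Applying (\ref{eqn.target}) to $-y$ supplies the remaining points in (\ref{eqn.goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $r$ be large and even, and put $N_0:=\exp(r^{1+3\epsilon})$ and $N:=\lceil10rN_0\rceil$. Suppose that $[N]$ has an $(r/2)$-colouring with no monochromatic solution. Adjoining the negatives of the colour classes gives an $r$-colouring of $\{\pm1,\dots,\pm N\}$ with the same property.

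Start with the fine frame having $E=\R$, $\Lambda=N_0^{-1}\Z$ and $\pi(\lambda)=N_0\lambda$. It satisfies
\begin{equation}\label{eqn.inv}
|\pi(\lambda)|\leq N_0|\lambda|\text{ for all }\lambda,\quad\text{and}\quad|\lambda|\geq1\text{ for all non-zero }\lambda\in\ker\pi.
\end{equation}
Both properties survive extending, stretching and cutting.

Suppose that the current frame is fine with $1\leq\dim E\leq r^2/2$. Then $\Lambda$ has a non-zero vector of length at most $3\eta$, so by (\ref{eqn.inv}) the map $\pi$ extends to a non-zero linear functional on $E$. By Lemma \ref{lem.mass} it follows that $\gamma_{\Lambda,0}(\ker\pi)\leq2\eta$, and also that $\gamma_{\Lambda,0}\{|\lambda|>10r\}\leq1/81+\eta$. Thus $0<|\pi(\lambda)|\leq N$ with probability at least $1/2$, and some colour class $A$ has $\gamma_{\Lambda,0}(\pi^{-1}(A))\geq1/(2r)$. Use Lemma \ref{lem.iteration} to pass to a refinement, and repeat.

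The quantities $S(A;\cF)$ are at most $1$ and never decrease. The one which is increased at a given step is at least $1/(2r)$ beforehand. So each colour class is chosen $O(r^\epsilon L)$ times, and the process stops after $O(r^{1+\epsilon}L)$ steps. Throughout, the dimension is $O(r^{1+\epsilon}L^9)$, which is less than $r^2/2$. The process can therefore only stop by reaching dimension $0$.

To see that this cannot happen, consider
\begin{equation*}
\Phi:=\log\det\Lambda+(\dim E)\log(r^2/\eta).
\end{equation*}
Initially $\Phi=-r^{1+3\epsilon}+O_k(L)$. Pruning does not increase $\Phi$, so each refinement increases it by $O_k(L^9+r^\epsilon L)$. Hence $\Phi$ remains negative, whereas $\Phi=0$ in dimension $0$. This contradiction shows that $\Rado_M(r/2)\leq N$. It follows that $\Rado_M(r)\leq\exp(r^{1+4\epsilon})$ for all large $r$, and $\epsilon=O_k(\delta)$.
\end{proof}

\appendix

\section{Gaussian solutions}

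Here $(a_i)_{i\in J}$ are non-zero vectors in the Euclidean space $\R^k$, and $w$, $T_J$ and $\tau$ are as in \S\ref{sec.toy}. The construction in the second part of the next lemma is a weighted form of one used by Saunderson, Chandrasekaran, Parrilo and Willsky \cite{SCPW}.

\begin{lemma}\label{lem.coupling}
Suppose that $\tau(J)>0$. Then there are $b_i\in\R^k$ with $|b_i|\leq1/\tau(J)$ such that $\sum_{i\in J}a_i\otimes\langle b_i,e\rangle=e$ for every $E$ and every $e\in\R^k\otimes E$.

If moreover $|a_i|\leq\tau(J)/10$ for all $i$, then there is a centred Gaussian vector in $\R^J$ whose coordinates have variance $1$ and whose support is $W:=\{x\in\R^J:\sum_ix_ia_i=0\}$.
\end{lemma}
\begin{proof}
For the first part take $b_i:=T_J^{-1}a_i/|a_i|$. For the second, the matrix $P$ with entries $P_{ij}:=1_{i=j}-\langle b_i,a_j\rangle$ is a projection onto $W$. Write $P_{ij}^2=1_{i=j}+\Delta_{ij}$. For each $i$,
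\begin{equation*}
\sum_j|\Delta_{ij}|\leq2|\langle b_i,a_i\rangle|+\sum_j\langle b_i,a_j\rangle^2\leq\frac2{10}+\frac{\tau(J)}{10}\langle T_Jb_i,b_i\rangle\leq\frac3{10}.
\end{equation*}
By the Neumann series, the equations $\sum_jP_{ij}^2\nu_j=1$ for $i\in J$ have a solution with $|\nu_j-1|\leq3/7$ for all $j$. Now apply $P$ to a vector of independent centred Gaussians with variances $\nu_j$.
\end{proof}

Independent copies of this vector, one for each element of an orthonormal basis of $E$, form a Gaussian solution for $J$ in $E$.

\begin{lemma}\label{lem.split}
Suppose that $|a_i|\leq\mu$ for all $i\in J$, and that $p_1,\dots,p_n\geq0$ sum to $1$. Then $J$ has a partition into sets $J_1,\dots,J_n$ with $\|T_{J_j}-p_jT_J\|=O_k(\mu)$ for all $j$.
\end{lemma}
\begin{proof}
The operators $T_{\{i\}}-|a_i|T_J/w(J)$ have norm at most $2\mu$ and sum to zero. By the Steinitz lemma \cite{GS}, they can be ordered so that all partial sums have norm $O_k(\mu)$. Cut this order into intervals $J_j$ with $|w(J_j)-p_jw(J)|\leq2\mu$. The claim follows since $\|T_J\|\leq w(J)$.
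\end{proof}

\section{Gaussians on lattices}

The Gaussian on a sufficiently fine lattice behaves like the continuous Gaussian. This principle is familiar from \cite{Ban} and from the smoothing parameter of Micciancio and Regev \cite{MR}. The following elementary version is enough for us.

\begin{lemma}\label{lem.mass}
Suppose that $\Lambda$ spans $E$ and has covering radius at most $\zeta$, and that $v\in E$. Then
\begin{equation*}
e^{-\zeta^2/2}\leq\Theta(v):=\det\Lambda\sum_{\lambda\in\Lambda}\phi(\lambda-v)\leq e^{\zeta^2/2}.
\end{equation*}
If $\lambda$ has law $\gamma_{\Lambda,v}$, and $u$ is independent and uniform on the Voronoi cell of $\Lambda$, then the law of $\lambda+u-v$ is within $\zeta$ of $\gamma$ in total variation.
\end{lemma}
\begin{proof}
The Voronoi cell is symmetric and lies in the ball of radius $\zeta$, and $\Theta$ has mean $1$ on every translate of it. Since $\cosh\geq1$,
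\begin{equation*}
\Theta(v+u)+\Theta(v-u)\geq2e^{-|u|^2/2}\Theta(v)\text{ for all }u,v\in E.
\end{equation*}
Averaging over $u$ in the cell gives the upper bound. Taking $v=0$ gives $\Theta(u)\geq e^{-|u|^2/2}\Theta(0)$, because $\Theta$ is even. By Poisson summation $\Theta(0)\geq1$, and the lower bound follows by periodicity.

For the last part, the relative entropy of the law of $\lambda+u-v$ with respect to $\gamma$ is
\begin{equation*}
\E\log\frac{\phi(\lambda-v)}{\Theta(v)\phi(\lambda+u-v)}=\frac12\E|u|^2-\log\Theta(v)\leq\zeta^2,
\end{equation*}
and we apply Pinsker's inequality.
\end{proof}

\begin{lemma}\label{lem.discrete}
Suppose that $(a_i)_{i\in J}$ are non-zero integer vectors with $|a_i|\leq\tau(J)/10$, any $|J|-1$ of which generate $\Z^k$. Suppose that $\Lambda$ spans $E$ and has covering radius at most $\zeta$, and that $v_i\in E$ have $\sum_ia_i\otimes v_i\in\Lambda^k$. Then there are random $g_i\in\Lambda$ with $\sum_ia_i\otimes g_i=\sum_ia_i\otimes v_i$, such that the law of each $g_i$ is at most $\exp(O(\zeta^2))\gamma_{\Lambda,v_i}$. The implied constant depends only on the vectors $a_i$ and the norm on $\R^k$.
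\end{lemma}
\begin{proof}
Give $W$ the Euclidean norm $\|\cdot\|$ for which the Gaussian in Lemma \ref{lem.coupling} is standard. The functional $x\mapsto x_i$ on $W$ has norm $1$. So, writing $W_i$ for its kernel, we have $\|x\|^2=|x_i|^2+\|P_{W_i}x\|^2$, and the same holds in $W\otimes E$.

Choose $g\in\Lambda^J$ with $g-v\in W\otimes E$, with probability proportional to $\exp(-\|g-v\|^2/2)$. Fix $i\in J$ and $\lambda\in\Lambda$. Since the other vectors generate $\Z^k$, there are such $g$ with $g_i=\lambda$. They form a coset of the lattice $(W_i\cap\Z^J)\otimes\Lambda$, which spans $W_i\otimes E$ and has covering radius $O(\zeta)$. By Lemma \ref{lem.mass}, their total weight is $\exp(-|\lambda-v_i|^2/2+O(\zeta^2))$ times a constant independent of $\lambda$.
\end{proof}

\section{A local version of Bogolyubov's lemma}

We need one result from \cite{San26}, which rests on the almost periodicity of Croot and Sisask \cite{CrS} and on Chang's theorem \cite{Cha}. The following is \cite[Proposition 3.5]{San26} with its parameters $\epsilon=1/4$, $\sigma=\tau=\alpha$ and $D=S+T$, and with a more generous lower bound on $m$.

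\begin{proposition}\label{prop.sanders}
There are absolute constants $C,c>0$ for which the following holds. Suppose that $\alpha\in(0,1]$, that $l\geq C\log(2/\alpha)$ and $m\geq Cl^2\log^4(2/\alpha)$ are integers, and that $B_0,\dots,B_4$ are non-empty subsets of a finite Abelian group with
\begin{gather*}
|B_0-B_1+l(B_2-B_2)|\leq2|B_0|,\qquad|B_0+B_2|\leq2|B_0|,\qquad|B_1+l(B_2-B_2)|\leq2|B_1|,\\
|B_2+mB_3|\leq2|B_2|,\qquad|B_3+B_4|\leq(1+c\alpha)|B_3|.
\end{gather*}
Suppose that $-S\subset B_0$ and $T\subset B_1$ have relative density at least $\alpha$. Then there is a set $\Gamma$ of at most $m$ characters such that $\|1_{S+T}\ast\mu\|_\infty\geq3/4$ for every probability measure $\mu$ supported on
\begin{equation*}
B_5:=\{z\in B_4-B_4:|\chi(z)-1|\leq c\alpha/m\text{ for all }\chi\in\Gamma\}.
\end{equation*}
\end{proposition}

Taking $\mu$ uniform on $\{0,z\}$ for $z\in B_5$, we see that $B_5\subset(S+T)-(S+T)$. The consequence we use is as follows, with the notation of \S\ref{sec.proof}.

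\begin{proposition}\label{prop.bog}
Suppose that $\Lambda$ has dimension at most $r^2$ and covering radius at most $\eta$, and put $\cB:=\{\lambda\in\Lambda:|\lambda|\leq r^{-2}\}$. Let $I_1,\dots,I_4\subset I$ be disjoint sets of size at most $k+1$, the columns in each of which generate $\Z^k$. For $i$ in their union let $Y_i\subset\cB$ have $|Y_i|\geq|\cB|/(16r)$. Then there are $x\in\Lambda^k$ with $|x|\leq1$, and a homomorphism $\theta:\Lambda\to(\R/\Z)^m$ with $m\leq L^8$, such that
\begin{equation*}
x+y\in\sum_{i\in I_1\cup\dots\cup I_4}a_i\otimes Y_i\quad\text{whenever }y\in\Lambda^k\text{ has }|y_j|,\|\theta(y_j)\|_\infty\leq\rho\text{ for all }j\in[k].
\end{equation*}
\end{proposition}
\begin{proof}
The bound on $x$ follows from the case $y=0$, so we may ignore it and work with the standard norm on $E^k$. Write $\cB(t)$ for the set of points of $\Lambda^k$ of norm at most $t$. The quantity $|\cB(t)|\det(\Lambda^k)$ lies between the volumes of the balls of radii $t\pm\sqrt k\eta$, in a space of dimension at most $kr^2$. Hence
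\begin{equation}\label{eqn.growth}
|\cB(t+t')|\leq\big(1+O_k(r^2t'/t)\big)|\cB(t)|\text{ whenever }\eta\leq t'\leq r^{-2}t,
\end{equation}
and the same is true for balls in $\Lambda$.

For $h\in[4]$ put $U_h:=\sum_{i\in I_h}a_i\otimes Y_i$. Let $x_h:=\sum_{i\in I_h}a_i\otimes u_i$, where the $u_i$ are independent and uniform on $\cB$. Then $x_h\in U_h$ with probability at least $\beta:=(16r)^{-k-1}$.

Put $t:=r^{-k-6}$. Since the columns in $I_h$ generate $\Z^k$, every $y\in\cB(t)$ can be written as $\sum_{i\in I_h}a_i\otimes z_i$ with $z_i\in\Lambda$ and $|z_i|=O_M(t)$. By (\ref{eqn.growth}), translation by $y$ moves the law of $x_h$ by $O_M(r^{-k-2})\leq\beta/2$ in total variation. So $x_h+y\in U_h$ with probability at least $\beta/2$.

Let $B_j:=\cB(tr^{-3j})$ for $0\leq j\leq3$, let $B_4:=\cB(r^{-3k-21})$, and put $\alpha:=r^{-2k-3}\leq\beta^2/4$. By independence and averaging, we can fix $x_1,\dots,x_4$ so that the sets
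\begin{equation*}
S:=\{y\in B_0:x_1+y\in U_1,\ x_2-y\in U_2\},\qquad T:=\{y\in B_1:x_3+y\in U_3,\ x_4-y\in U_4\}
\end{equation*}
have relative density at least $\alpha$ in $B_0$ and $B_1$ respectively. With $x:=x_1+x_2+x_3+x_4$ we then have
\begin{equation*}
x+(S+T)-(S+T)\subset U_1+U_2+U_3+U_4.
\end{equation*}

By (\ref{eqn.growth}), the five inequalities in Proposition \ref{prop.sanders} hold with $l=\lceil C\log(2/\alpha)\rceil$ and with $\lfloor L^7\rfloor$ in place of $m$. We apply that proposition in $\Lambda^k/p\Lambda^k$, where $p$ is so large that reduction modulo $p$ is injective on $\cB(1)$. This ball contains all the sets involved. Each of the resulting characters has the form $y\mapsto\exp(2\pi i\sum_j\theta_j(y_j))$ for homomorphisms $\theta_j:\Lambda\to\R/\Z$. Let $\theta$ have all of these homomorphisms, at most $kL^7\leq L^8$ in number, as its coordinates.

If $y$ is as in the statement, then $y\in B_4$, and each of the characters has $|\chi(y)-1|\leq2\pi k\rho\leq c\alpha/L^7$. Therefore $y\in(S+T)-(S+T)$, which completes the proof.
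\end{proof}

\begin{thebibliography}{MMPZ26}

\bibitem[Ban93]{Ban}
W.~Banaszczyk. New bounds in some transference theorems in the geometry of numbers. \emph{Math. Ann.}, 296:625--635, 1993.

\bibitem[Bou99]{Bou}
J.~Bourgain. On triples in arithmetic progression. \emph{Geom. Funct. Anal.}, 9(5):968--984, 1999.

\bibitem[Cha02]{Cha}
M.-C. Chang. A polynomial bound in Freiman's theorem. \emph{Duke Math. J.}, 113(3):399--419, 2002.

\bibitem[CP20]{CP}
J.~Chapman and S.~Prendiville. On the Ramsey number of the Brauer configuration. \emph{Bull. Lond. Math. Soc.}, 52(2):316--334, 2020.

\bibitem[CS10]{CrS}
E.~S. Croot and O.~Sisask. A probabilistic technique for finding almost-periods of convolutions. \emph{Geom. Funct. Anal.}, 20(6):1367--1396, 2010.

\bibitem[CS17]{CS}
K.~Cwalina and T.~Schoen. Tight bounds on additive Ramsey-type numbers. \emph{J. Lond. Math. Soc.}, 96(3):601--620, 2017.

\bibitem[FK06]{FK}
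J.~Fox and D.~J. Kleitman. On Rado's boundedness conjecture. \emph{J. Combin. Theory Ser. A}, 113(1):84--100, 2006.

\bibitem[GS80]{GS}
V.~S. Grinberg and S.~V. Sevast'yanov. Value of the Steinitz constant. \emph{Funct. Anal. Appl.}, 14:125--126, 1980.

\bibitem[GT09]{GT}
B.~J. Green and T.~C. Tao. New bounds for Szemer\'edi's theorem, II: a new bound for $r_4(N)$. In \emph{Analytic number theory}, pages 180--204. Cambridge Univ. Press, 2009.

\bibitem[HLPP26]{HLPP}
S.~Hegde, A.~Lott, G.~Petridis, and N.~R. Ponagandla. Refined upper bounds on Schur-like numbers, 2026. arXiv:2608.03661.

\bibitem[HST26]{HST}
D.~M. Hua, A.~Song, and S.~Tudose. On Talagrand's convexity conjecture, 2026. arXiv:2605.10908.

\bibitem[Ko\'s25]{Kos}
T.~Ko\'sciuszko. Schur-like numbers and a lemma of Shearer, 2025. arXiv:2507.21656.

\bibitem[Mau91]{Mau}
B.~Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.}, 1(2):188--197, 1991.

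\bibitem[MMPZ26]{MMPZ}
R.~Miyazaki, E.~Mulrenin, C.~Pohoata, and M.~Zheng. Improved Ramsey bounds for generalized Schur equations, 2026. arXiv:2605.15147.

\bibitem[MR07]{MR}
D.~Micciancio and O.~Regev. Worst-case to average-case reductions based on Gaussian measures. \emph{SIAM J. Comput.}, 37(1):267--302, 2007.

\bibitem[MRW11]{MRW}
G.~Maze, J.~Rosenthal, and U.~Wagner. Natural density of rectangular unimodular integer matrices. \emph{Linear Algebra Appl.}, 434(5):1319--1324, 2011. arXiv:1005.3967.

\bibitem[Rad33]{Rad}
R.~Rado. Studien zur Kombinatorik. \emph{Math. Z.}, 36:424--480, 1933.

\bibitem[San20]{San20}
T.~Sanders. Bootstrapping partition regularity of linear systems. \emph{Proc. Edinb. Math. Soc.}, 63(3):630--653, 2020. arXiv:1904.07581.

\bibitem[San26]{San26}
T.~Sanders. On Rado's single equation theorem, 2026. arXiv:2603.18179.

\bibitem[Sch16]{Sch}
I.~Schur. \"Uber die Kongruenz $x^m+y^m\equiv z^m \pmod p$. \emph{Jahresber. Dtsch. Math.-Ver.}, 25:114--117, 1916.

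\bibitem[SCPW12]{SCPW}
J.~Saunderson, V.~Chandrasekaran, P.~A. Parrilo, and A.~S. Willsky. Diagonal and low-rank matrix decompositions, correlation matrices, and ellipsoid fitting. \emph{SIAM J. Matrix Anal. Appl.}, 33(4):1395--1416, 2012.

\bibitem[Shk10]{Shk}
I.~D. Shkredov. Fourier analysis in combinatorial number theory. \emph{Russian Math. Surveys}, 65(3):513--567, 2010.

\bibitem[Son26]{Son}
A.~Song. Sum of Gaussian vectors and large sets, 2026. arXiv:2602.22342.

\bibitem[Tal96]{Tal}
M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.}, 6(3):587--600, 1996.

\end{thebibliography}

\end{document}
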